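# Forbidden vertex-minors: proofs of Geelen's weak structural conjecture and simulation conjecture

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The *cut-rank* $\rho_G(X)$ is the binary rank of the adjacency matrix between $X$ and $V\setminus X$. A graph is *$k$-rank-connected* if $|V|\ge2k$ and $\rho_G(X)\ge\min(|X|,|V\setminus X|,k)$ for all $X$. A set $I$ is *well-linked* if $\rho_G(X)\ge\min(|I\cap X|,|I\setminus X|)$ for all $X$. A *rank-$p$ perturbation* adds a symmetric binary matrix of rank at most $p$ to the adjacency matrix and clears the diagonal.

A *three-point diagram* for a graph partitions its vertices into parts and gives each part three private points on a circle. Each vertex receives either no chord or a chord joining two points of its part. Vertices in different parts are adjacent exactly when their chords cross. Adjacency within a part is arbitrary.

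Call a graph *$H$-free* if it has no vertex-minor isomorphic to $H$.

**Theorem A.** For every $H$ there is $p$ such that the following holds for each sufficiently large fixed $k$. Let $G$ be $H$-free with a well-linked set $I$ of size $k$. Then some rank-$p$ perturbation of $G$ has a three-point diagram in which each part contains at most $p+2$ vertices of $I$. The perturbation and diagram can be found in randomized polynomial time.

This implies two conjectures of Geelen, recorded in [13].

**Theorem B (weak structural conjecture).** For every $H$ there are $k,p$ such that every $k$-rank-connected $H$-free graph is a rank-$p$ perturbation of a circle graph.

**Theorem C (simulation conjecture).** For every $H$, measurement-based quantum computation on $H$-free graph states can be simulated classically in randomized polynomial time.

### Previous work

The strongest structural results so far are the grid theorem [9] and the local structure theorem in McCarty's thesis [13], an analogue of the Flat Wall Theorem. Davies and Jena [7] derive consequences of Theorem B assuming it as a conjecture. A structure theorem of Geelen, McCarty and Wollan is announced as forthcoming in [1]; to my knowledge no proof has appeared. Theorem C was known for bounded rank-width and for circle graphs [12]; see [11], where the general case is listed as open.

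Adding vertices one at a time to a circle graph, and recording perturbations as signatures, are ideas from the programme of [1, 13]. The main new tool here is Theorem 5. It reads Naji's equations as the vanishing of an alternating trilinear form, and proves a robust version of Naji's theorem.

### Quoted results

- **(Q1)** [9] For every circle graph $J$, every graph of large enough rank-width has a $J$ vertex-minor. Containment of $J$ is testable in polynomial time.
- **(Q2)** [15, 16] If $J$ is vertex-minor-minimal with rank-width at least $r$, every cut of rank $\ell<r$ has a side of size at most $6^\ell$. A well-linked set of size $k$ forces rank-width at least $k/3$. Also, circle graphs have unbounded rank-width (see [11]).
- **(Q3)** [10, Lemmas 2.1 and 2.2] In a connected graph with no split, every solution $\beta$ of Naji's equations comes from an oriented chord diagram: $\beta(u,v)=1$ exactly when the head of $v$ is to the left of $u$.
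- **(Q4)** [5] A 4-edge-connected graph of large tree-width immerses a large grid.
- **(Q5)** [17, (5.4)] Suppose a graph has $2k$ terminals and a clique minor that is large in terms of $k$. If no set of fewer than $2k$ vertices separates the terminals from a branch set it avoids, then every pairing of the terminals is realized by disjoint paths.
- **(Q6)** [14] Let $b$ be a vertex of a signed 4-edge-connected Eulerian graph. Suppose every decomposition into $\deg(b)/2$ closed trails through $b$ has at most $j$ odd trails. Then, after switching, some $X\ni b$ spans at most $j$ odd edges and has $|\delta(X)|\le4j$. This is immediate from the min–max theorem of [14].
- **(Q7)** [4] If $G$ and an $H$-free graph on the same vertex set are both vertex-minors of a graph with $t$ more vertices, then $G$ is $(t+1)H$-free.

Throughout, "bounded" means bounded in terms of the parameters of the statement being proved.

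## 2. Lagrangians and networks

We use Bouchet's isotropic systems [2], with a boundary added.

Let $R$ be an even set of *root points* and $V$ a set of *qubits*. Give each qubit a copy of the even-weight code of length 3. Let $\mathcal S$ be the direct sum of these copies and $\mathbb F_2^R$, with the dot product. Write $\mathbf 1$ for the indicator of $R$.

A subspace $K\subseteq K^\perp$ has *deficiency* $|R|/2+|V|-\dim K$. It is a *Lagrangian* if the deficiency is zero. The *distance* between Lagrangians $L,L'$ is $\dim L/(L\cap L')$.

Put $W=K^*$. Vectors of $\mathcal S$ act as functionals on $K$. Let $e_a\in W$ be the image of the root point $a$, and $K_X\subseteq W$ the image of the qubit spaces of $X\subseteq V$. Define $\rho(X)=\dim K_X-|X|$.

A *measurement* $m$ of $X$ chooses a nonzero vector $m_v$ at each $v\in X$; by default $X=V$. The *minor* $K/m$ consists of the vectors of $K$ whose $v$-component lies in $\langle m_v\rangle$ for all $v\in X$, with those components deleted. If $X=V$, the minor is a code on $R$, called an *outcome*.

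Call $m$ *admissible* if the $m_v$ are independent in $W$. Then $(K/m)^*=W/\langle m\rangle$, and $K^\perp/K$ is unchanged. Call $K$ *admissible* if it has an admissible measurement of $V$.

We use the following standard facts about a Lagrangian $L$.

**(F1)** If $R=\emptyset$, then in suitable bases $\mathsf X_v,\mathsf Z_v$ we have $L=L(G):=\langle \mathsf X_u+\sum_{v\sim u}\mathsf Z_v\rangle$ for a graph $G$. Minors correspond to vertex-minors, and $\rho=\rho_G$. Two Lagrangians at distance $t$ have $\rho$-values within $t$. They are also minors of one Lagrangian with $t$ more qubits, so (Q7) applies to them.

**(F2)** Every minor of $L$ arises from an admissible measurement. Indeed, if $m_v\in L$, then $v$ is a direct summand and the choice of $m_v$ is immaterial. We always choose admissible measurements when taking minors.

**(F3)** The space $L_X$ of vectors supported on $X\subseteq V$ has dimension $|X|-\rho(X)$. The set $X$ is attached to the rest through the $2\rho(X)$-dimensional symplectic space $L_X^\perp/L_X$, where $\perp$ is taken within $X$. Two things follow.

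- For any measurement $m$ of $X$, $L$ is within distance $2\rho(X)$ of the direct sum of $L/m$ and a Lagrangian on $X$.
- If measuring part of $X$ leaves $X'$ with the same value of $\rho$, then $L$ is recovered by *substituting* $X$ for $X'$.

A *network* is a graph in which each node carries a Lagrangian whose root points are its half-edges. Dangling half-edges are the root points of the network, and an edge may join two of them. A *flow* chooses a vector at each node so that the choices agree along edges. Projecting flows to the qubits and root points gives the Lagrangian of the network. We write $\delta(Z)$ for the edges leaving a set $Z$ of nodes, and call $|\delta(Z)|$ the *order* of $Z$.

A *plain node* has degree 4 and one qubit. The three nonzero qubit vectors $z$ correspond to the three pairings of the half-edges. The Lagrangian is spanned by the vectors $z+\{a,b\}$ with $\{a,b\}$ in the pairing of $z$. A *triangle* is three plain nodes joined pairwise by one edge. As in (F3):

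**(F4)** If $L$ contains $z+\{a,b\}$, with $z\neq0$ supported on one qubit $v$, then $L$ is a plain node carrying $v,a,b$, joined by two edges to a minor of $L$ without $v$.

A *matching* is a code spanned by a partition of $R$ into pairs. A Lagrangian is *flat* if all its outcomes are matchings. Self-dual codes of length at most 6 are matchings, so networks whose nodes have degree at most 6 are flat. A self-dual code is a matching exactly when all its triple intersections are even, since it is then closed under intersection.

## 3. The generic measurement

Let $K$ be admissible. Choose bases $a_v,b_v$ of the qubit spaces. Over $F=\mathbb F_2(x_v:v\in V)$, the *generic measurement* is $m_v=a_v+x_vb_v$. Put $Q=W_F/\langle m\rangle$, and use a bar for images in $\Lambda Q$. Put $c_v=\bar b_v$ and $\omega_v=a_v\wedge b_v$. In exterior products, $m_X$ means $\bigwedge_{v\in X}m_v$, and $m$ means $m_V$.

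Matroid terms refer to the vectors $c_v$. By Rado's theorem, $I\subseteq V$ has rank $\min_{X\supseteq I}\rho(X)$. In particular a closed set $X$ has rank $\rho(X)$.

We use one interpolation fact repeatedly. A polynomial that is homogeneous of degree at most 2 in each $m_v$, and vanishes at all $3^{|V|}$ measurements, is zero. Consequently, a multilinear function that vanishes at all admissible measurements is zero: multiply it by $m$.

The next lemma is an exterior analogue of a theorem of Conca and Herzog [6].

**Lemma 1.** Let $\eta\in\Lambda W$ satisfy $\eta\wedge m=0$ identically. Then, over $F$ and with $m$ generic, $\eta$ lies in the ideal generated by the $\omega_v$ and by the $m_C$ for circuits $C$. Hence, over $\mathbb F_2$, it lies in the ideal generated by the spaces $\Lambda^{\rho(X)+1}K_X$.

*Proof.* All these generators satisfy the same identity as $\eta$. Suppose $\eta$ lies in the $j$th power of the ideal $(m_v:v\in V)$. Modulo the next power, write $\eta\equiv\sum_{|I|=j}m_I\wedge\eta_I$ with $\eta_I\in\Lambda Q$. Wedging with $b_I\wedge m_{V\setminus I}$ gives $c_I\wedge\eta_I=0$.

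So either $I$ contains a circuit, or $\eta_I\in(c_v:v\in I)$. In both cases, subtracting multiples of the generators removes this term modulo the next power. Induct on $j$. ∎

Say that $K$ has *level $k$* if, in every admissible outcome, any fewer than $k$ words have even intersection. Every $K$ has level 3, and a Lagrangian is flat exactly when it has level 4.

**Lemma 2.** If $K$ has level $k$, some $\eta\in\Lambda^kW$ restricts on every admissible outcome to the parity of $k$-fold intersection. To verify level $k$, it suffices to check the measurements admissible for one admissible subspace of $K$.

*Proof.* Let $\mathfrak a$ be the augmentation ideal of the group algebra $\mathbb F_2[W]$. The associated graded algebra is $\Lambda W$. The image of $\sum_a[e_a]$ in $\mathbb F_2[W/\langle m\rangle]$ lies in $\mathfrak a^k$ exactly when the stated intersections are even. Its class in degree $k$ is then the intersection form.

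Suppose $\sum_a[e_a]$ has leading term $\eta$ of degree less than $k$. By interpolation, $\eta\wedge m=0$ identically. By Lemma 1, we can cancel $\eta$ using multiples of the $(\rho(X)+1)$st powers of the augmentation ideals of the groups $K_X$. These powers vanish modulo every admissible $m$, because the image of $K_X$ has dimension at most $\rho(X)$. Repeat until degree $k$ is reached. ∎

## 4. Flat Lagrangians are networks

A node is *normal* if it has degree 0, or if it has no nonempty qubit set with $\rho=0$ and one of the following holds:

- it has degree 4 and a plain minor;
- it has degree 6 and a triangle minor.

A normal node has every pairing of its half-edges as an outcome. Its only vectors supported on half-edges are $0$ and $\mathbf 1$. Equivalently, every even set of half-edges extends to a vector of the node.

**Lemma 3.** Every Lagrangian with $|R|\le6$ is a network of normal nodes of degree at most $|R|$. If $|R|=6$ and $V$ is not a union of two sets with $\rho\le1$, there is a triangle minor.

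*Proof.* Split off qubit sets with $\rho=0$, and pairs of root points that belong to $L$. If root points remain, then $\rho(V)=|R|/2-1$.

If $|R|=4$, some $c_v$ is nonzero. Measuring the other qubits while keeping $\dim K_v=2$ gives a plain node.

If $|R|=6$ and $V$ splits into two sets with $\rho=1$, then the even subsets of $R$ modulo $\mathbf 1$ split into two symplectic planes. These are the even subsets of two complementary triples. So $L$ is two nodes of degree 4 joined by an edge.

For the last assertion, take a minimal minor with the stated property. By (F3), every set with $\rho\le1$ has size $\rho$.

Some vector is supported on exactly three qubits. Otherwise $|V|\geq4$, and after measuring one qubit $w$, no two-element set has $\rho\le1$. For each of two choices of $m_w$, the set $V-w$ is covered by two sets with $\rho\le1$. One set of the first cover has at least three elements, so two of them, $i$ and $j$, share a set of the second cover. Then $b_i\wedge b_j\wedge m$ vanishes for two values of $m_w$, hence identically. This puts $i,j$ in a set with $\rho\le1$, a contradiction.

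Take this vector $z_i+z_j+z_k$, and measure all other qubits while keeping $\dim(K_i+K_j)=4$. Each of $z_i,z_j,z_k$ then extends by a pair of root points to a vector of the minor, and the three pairs are disjoint. By (F4), the minor is a triangle. ∎

**Theorem 4.** Every flat Lagrangian $L$ is a network of normal nodes.

*Proof.* Induct on $|V|$. By Lemma 3, nodes of degree at most 6 suffice, and we may assume $|R|\ge8$. By substitution, we may assume there are no loops or parallel pairs among the $c_v$.

*Long lines.* Suppose a closed set $X$ of rank 2 has at least four elements. Regard $L_X^\perp/L_X$ as the even subsets of six root points modulo $\mathbf 1$. Lemma 3 reduces $X$ to three qubits with $\rho=2$, whose unique nonzero internal vector $z$ involves all three. By induction this minor of $L$ is a normal network. By (F4), we may assume that any node containing exactly one of the three qubits is plain.

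Take a flow representing $z$, and let $Z$ be the set of nodes where it is nonzero. Edges leaving $Z$ have value zero. At a node of $Z$ containing none of the three qubits, the flow is $\mathbf 1$. So $Z$ has order at most $2+2+2$, $4+2$ or $6$, according as the qubits occupy three, two or one nodes. Merge $Z$ into one node and substitute $X$ back.

*A trilinear identity.* We may now assume that all lines have at most three points. Let $\tau\in\Lambda^3W$ be the parity of triple intersection over all coordinates of $\mathcal S$. Flatness says $\tau\wedge m=0$. Lemma 1 gives
$$\tau=\sum_v t_v\wedge\omega_v+\sum_C s_Cm_C,$$
where $C$ ranges over the three-point lines.

Let $z$ be the nonzero vector supported on such a line $C$. Contract the identity with $z$, and reduce modulo $z_v$ for $v\in C$ and $m_v$ for $v\notin C$. Every term vanishes except $s_C\,\iota_zm_C$. Moreover $\iota_zm_C$ survives, since the five-dimensional space $K_C$ injects modulo $m_{V\setminus C}$. Thus every $s_C$ is zero, and over $\mathbb F_2$ we can write
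$$\tau=\sum_v t_v\wedge\omega_v.\tag{1}$$

Contracting with $\mathbf 1$ gives $\sum_v(1+t_v(\mathbf 1))\omega_v=0$. No nonempty set has $\rho=0$, so every $t_v(\mathbf 1)=1$.

Let $\mathcal P$ be the multiset consisting of the $e_a$ and the four points of each plane $t_v+K_v$. Expanding cubes shows that (1) says $\sum_{q\in\mathcal P}q^{\otimes3}=0$.

It suffices to prove that every point of $\mathcal P$ has even multiplicity. Pairing equal points then defines a network of plain nodes whose Lagrangian contains $L$, and hence equals $L$.

*Closing the root.* Take a large toroidal grid of plain nodes with odd side lengths. Its only cuts of order at most 4 are trivial, so its circle graph is connected and has no split [2]. Cut $|R|/2$ far-apart edges, and join their ends to the pairs of one outcome of $L$. The result is $L(G)$ for some graph $G$.

Every cut of $G$ with at least two vertices on each side has rank at least 2. If both sides contain two grid nodes, this holds in the grid minor. Otherwise one side is $X$ or $X+y$, with $X\subseteq V$ and $y$ a grid node. Its rank is then $\rho(X)$ or $\rho(X)+1$, because the cut grid minus $y$ is connected. So $G$ is connected and has no split.

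At each grid node, the four edge functionals form a plane. Together with the planes $t_v+K_v$, their cubes sum to zero. Restricting to a complement of the all-ones flow, we obtain (1) for $L(G)$.

*Naji's equations.* Let $g_u$ be the standard generators of $L(G)$, let $A$ be the adjacency matrix, and put $\beta(u,v)=t_v(g_u)$. On distinct $u,v,w$, identity (1) reads
$$\sum_{\rm cyclic}A_{vw}\bigl(\beta(u,v)+\beta(u,w)\bigr)=[\,\{u,v,w\}\text{ spans at least two edges}\,].$$
The one-edge cases are Naji's second equations. Summing the other cases around an induced cycle shows that $\beta(u,v)+\beta(v,u)+1$ sums to zero on every cycle. It is therefore the indicator of a cut.

For $v$ on one side of this cut, add to $t_v$ the functional $g_u\mapsto A_{uv}$, which lies in $K_v$. The planes are unchanged, and all of Naji's equations now hold. By (Q3), $\beta$ comes from a chord diagram.

Each arc between consecutive chord ends defines the functional $g_u\mapsto[\text{the arc is left of }u]$. The four arcs at the ends of $v$ give exactly $t_v+K_v$, and each arc occurs twice. So all multiplicities are even.

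Every point takes the value 1 on the all-ones flow, so this remains true before restriction. The grid planes contribute exactly the $e_a$ modulo 2. Hence all multiplicities in $\mathcal P$ are even. ∎

## 5. The robust theorem

The *slice rank* of an alternating trilinear form is the least codimension of a subspace on which it vanishes. The slice rank of a self-dual code is that of its triple-intersection form.

**Theorem 5.** If every outcome of a Lagrangian $L$ has slice rank at most $d$, then $L$ is within bounded distance of a flat Lagrangian. The bound depends only on $d$, and not on $|R|$ or $|V|$.

Starting from $K=L$, we make boundedly many moves of three kinds.

- **Cut.** Replace $W$ by $W/\langle u\rangle$ for some $u\in W$. Alternatively, replace it by $W/K_X$ for a closed set $X$ of bounded rank, discarding $X$. Afterwards, quotient by $K_Y$ and discard $Y$, where $Y$ is the largest minimizer of $\rho$. This last step does not increase the deficiency, and it leaves $K$ admissible and loopless.
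- **Measure.** Measure a closed set of bounded rank, using part of an admissible measurement.
- **Enlarge.** Adjoin an isotropic vector of $K^\perp$.

The deficiency stays bounded. The vectors of $K$ vanishing on a removed set also have bounded deficiency, so that set has bounded $\rho$ in any Lagrangian containing $K$. Any two Lagrangians containing $K$ are at bounded distance. By (F3), it therefore suffices to reach a flat Lagrangian.

### 5.1 Finding vectors defined over $\mathbb F_2$

For $\Sigma\subseteq Q$, let $\tilde\Sigma$ be its preimage in $W_F$. For $X\subseteq V$, put $F_X=\mathbb F_2(x_v:v\notin X)$. Let $\sigma_X:F\to F[[t]]$ replace $x_v$ by $x_v+t_v$ for $v\in X$. We use a descent principle:

**(D)** A vector of $W_F$ lying in the span of $\sigma_X\tilde\Sigma$ is an $F$-combination of vectors of $\tilde\Sigma$ defined over $F_X$.

To see this, expand the vector in a basis of $F$ over $F_X$. The equations of $\sigma_X\tilde\Sigma$ have coefficients in $F_X(x_v+t_v:v\in X)$, which is linearly disjoint from $F$ over $F_X$. So each component satisfies them.

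Call $\Sigma$ *$X$-constant* if it is spanned by images of vectors defined over $F_X$.

**Lemma 6.** Suppose there are no loops, $\Sigma\cap\langle c_i,c_j\rangle=0$ for all $i,j$, and $\Sigma$ is $X$-constant for every parallel class $X$. Then $\Sigma$ is spanned by images of vectors of $W$.

*Proof.* Fix a basis of $\Sigma$. For each class $X$, choose a lift $u^X$ of this basis consisting of $F$-combinations of $F_X$-vectors of $\tilde\Sigma$. Lifts differ only in their coordinates on the $m_v$. So there is one lift $u$ with $u\equiv u^X$ modulo $\langle m_v:v\notin X\rangle$ for every $X$.

Compare the direct summands $A=\langle\sigma_V\tilde\Sigma\rangle$ and $A'=\langle u,\sigma_Vm\rangle$ of $W_F[[t]]$. They agree when all variables outside any one class are set to zero.

If $A\ne A'$, write them as graphs of maps from $\tilde\Sigma$ to a complement. The lowest-degree part of the difference has coefficients in $\operatorname{Hom}(\tilde\Sigma,Q/\Sigma)$, independently of the complement. Some monomial in it involves $t_i$ and $t_j$ from different classes.

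Both $A+K_i$ and $A'+K_i$ have generators not involving $t_i$. Choosing a complement containing $b_i$, we see that the coefficient of this monomial has image in $\langle c_i\rangle$ modulo $\Sigma$. The same holds for $c_j$. These two lines are independent modulo $\Sigma$, a contradiction.

Hence $u\subseteq A$, and (D) with $X=V$ finishes the proof. ∎

In characteristic 2, trivectors have divided powers. If $\tau=\sum d_i$ with each $d_i$ decomposable, then $\sum_j\tau^{(j)}=\prod_i(1+d_i)$. This is well defined and commutes with linear maps. It satisfies $\iota_x\tau^{(j+1)}=\iota_x\tau\wedge\tau^{(j)}$. Slice rank at most $d$ implies $\tau^{(d+1)}=0$.

The *support* of $\bar\eta\in\Lambda^kQ$ is the least $\Sigma$ with $\bar\eta\in\Lambda^k\Sigma$. It is spanned by the $(k-1)$-fold contractions of $\bar\eta$.

**Lemma 7.** Let $\eta\in\Lambda^kW$. Boundedly many cuts make $\bar\eta=0$ if either

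(a) $\bar\eta$ has support of bounded dimension, or

(b) $k=3$ and $\bar\eta^{(d+1)}=0$.

*Proof.* First discard loops.

(a) Let $\Sigma$ be the support. If $\Sigma$ meets some $\langle c_i,c_j\rangle$ nontrivially, cut by the closure of $\{i,j\}$. This lowers $\dim\Sigma$.

Otherwise, let $X$ be a parallel class spanning $\langle c\rangle$. The space $c^\perp\subseteq Q^*$ is the annihilator of $K_X+\langle m_v:v\notin X\rangle$, so it is defined over $F_X$. It maps onto $\Sigma^*$. Contracting $\eta$ with $\Lambda^{k-1}(c^\perp)$ shows that $\Sigma$ is $X$-constant. Lemma 6 now gives $u\in W$ with $0\ne\bar u\in\Sigma$. Cutting by $u$ lowers $\dim\Sigma$.

(b) Write $\tau=\bar\eta$. If $V=\emptyset$, adjoin a dummy variable to $F$ for the next paragraph; specializing the resulting subspace to $\mathbb F_2$ then gives the required cuts.

*The slice rank is bounded.* Let $\zeta=\tau^{(j)}$ be the last nonzero divided power, with a nonzero coordinate on an index set $I$ of size $3j$. Every $q=\iota_x\tau$ satisfies $q\wedge\zeta=0$. If $q$ vanishes on $I\times I$, the coordinates of this equation on the sets $I+a+b$ show that $q$ has rank at most $4|I|$. This condition holds for $x$ in a subspace of bounded codimension. Over an infinite field, all forms in a linear space vanish on the radical of a member of maximum rank. So $\tau$ vanishes on some $E_0\subseteq Q^*$ of bounded codimension.

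*Regularization.* For $E\subseteq Q^*$, put $A(E)=\{\iota_\phi\tau:\phi\in\Lambda^2E\}$. The space $A(E_0)\subseteq E_0^\perp$ has bounded dimension. Given $E_i$, choose $D_i\subseteq E_i$ of dimension at most $2\dim A(E_i)$ with $A(D_i)=A(E_i)$. Put
$$E_{i+1}=\{x\in E_i:\iota_{x\wedge y}\tau=0\text{ for all }y\in D_i\}.$$

The spaces $A(E_i)$ decrease. So for some bounded $i$ we have $A(E_i)=\dots=A(E_{i+r})=:\Sigma$, with $r$ as large as we wish in terms of $\operatorname{codim}E_i$.

Modulo $\Sigma$, we have $\tau\in\Lambda^2(E_i^\perp)\wedge Q$. Hence
$$\tau=\sum_a u_a\wedge q_a+\tau',$$
where the $u_a$ are a basis of $\Sigma$, and $\tau'$ has support of dimension $s$ bounded in terms of $\operatorname{codim}E_i$.

The $\Sigma$-valued form $\phi\mapsto\iota_\phi\tau$ is surjective on each of the mutually orthogonal blocks $D_i,\dots,D_{i+r}$. So every nontrivial combination of the $q_a$, over any extension field, has rank at least $2r-2s$. For large $r$ this gives:

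**(∗)** Over any extension field, if $\dim Y\le\operatorname{codim}E_0+1$ and $\tau$ has support of dimension at most $s$ modulo $Y$, then $\Sigma\subseteq Y$.

Indeed, the $q_a$ remain independent on the annihilator $E$ of $Y$, $\Sigma$ and the two supports. Thus $\Sigma=A(E)\subseteq Y$.

If $\Sigma=0$, use (a). Otherwise, by (∗), killing a nonzero vector of $\Sigma$ lowers the slice rank over the algebraic closure. As in (a), it remains to show that $\Sigma$ is $X$-constant for a parallel class $X$ spanning $\langle c\rangle\not\subseteq\Sigma$.

*Constancy.* Work modulo $m_{V\setminus X}$. Split the quotient as $\langle m_v:v\in X\rangle\oplus Q$, with $c$ lifted into $K_X$. The shifted vectors $\sigma_Xm_v$ span $\langle m_v+k_vc:v\in X\rangle$, where the $k_v\in F[[t]]$ are formal coordinates. Thus
$$\sigma_X\tau=\tau+c\wedge\ell,$$
with $\ell$ a bivector linear in the $k_v$.

This trivector has support of dimension at most $s$ modulo $\sigma_X\Sigma$. By (∗), $\sigma_X\Sigma=\langle u_a+\lambda_ac\rangle$ for power series $\lambda_a$ without constant term. Reducing modulo this space shows that $\ell+\sum\lambda_aq_a$ has rank at most $2(s+\dim\Sigma+1)$.

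Its linear part in the $k_v$ obeys the same bound. Subtracting, and using the high rank of the $q_a$, we find that each $\lambda_a=\sum_v\lambda_{av}k_v$ is linear. So the vectors $u_a+\sum_v\lambda_{av}m_v$ lie in the span of $\sigma_X\tilde\Sigma$. Apply (D). ∎

### 5.2 Returning to a Lagrangian

**Lemma 8.** Suppose $K\ni\mathbf 1$ has bounded deficiency and level $k$, where $4\le k\le\infty$. After boundedly many measuring moves:

(a) if $k<\infty$, the form $\bar\eta$ of Lemma 2 has support of bounded dimension;

(b) if $k=\infty$, either $K$ is a Lagrangian, or it has a proper enlargement of level $\infty$.

*Proof.* For admissible $m$, write $C_m=K/m$. Identify $C_m^\perp/C_m$ with the symplectic space $\Gamma=K^\perp/K$. For $l\le k-2$, the span $C_m^l$ of intersections of $l$ words lies in $C_m^\perp$. Put
$$\Delta_l=\sum_m C_m^l/C_m\subseteq\Gamma .$$
Then $\Delta_1=0$, and $\Delta_l=\Delta_{l-1}$ for $l>\dim\Gamma+1$. For $l\ge2$, intersection defines
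$$G_l(m)\in\Lambda^l(W/\langle m\rangle)\otimes\Delta_l/\Delta_{l-1}.$$

*The function $f_l=G_l\wedge m$ extends multilinearly to all measurements.* Let $0\ne w\in\Delta_{l-1}^\perp$. By Lemma 2, $K+\langle w\rangle$ has level $l+1$; let $\eta_w$ be its form. Since $l+1<k$, the product $\eta_w\wedge m$ vanishes on $K$. Hence $\eta_w\wedge m=w^*\wedge f_w(m)$, where $w^*$ is the functional with kernel $K$ and $f_w$ is multilinear with values in $\Lambda W$. At admissible $m$, $f_w=\langle w,f_l\rangle$. By interpolation, $f_w$ is linear in $w$ and vanishes for $w\in\Delta_l^\perp$. This gives the extension.

If $m$ is inadmissible, choose $0\ne z\in K^\perp\cap\langle m\rangle$. Then $f_w(m)=0$ whenever $w\cdot z=0$. So the second tensor factor of every $f_l(m)$ is a multiple of the same isotropic vector $z$.

*We can make every $G_l$ generically surjective onto $\Delta_l/\Delta_{l-1}$.* Suppose instead that
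$$N=\{w\in(\Delta_{l-1}^\perp/\Delta_l^\perp)_F: f_w=0\}\neq0 .$$

In an $e$-dimensional space of $l$-vectors, the vectors dividing some nonzero member span at most $el$ dimensions. To see this, extend independent divisors to a basis, and choose $e$ monomials on which the space projects injectively. Every one of those divisors occurs in one of these monomials.

Apply this to the space of the $\langle w,G_l\rangle$ at the generic point. Let $X$ consist of the $v$ with $c_v$ in the span of the divisors. It is closed and has bounded rank. For $v\notin X$, the condition $f_w=0$ is equivalent to $f_w\wedge b_v=0$, which does not involve $x_v$. So $N$ is defined over $\mathbb F_2(x_v:v\in X)$.

Choose coordinates so that $x=0$ is admissible. Take a nonzero polynomial vector in $N$. Set the variables of $X$ to zero one at a time, each time first dividing by the largest possible power of that variable. We obtain $w\in\Delta_{l-1}^\perp\setminus\Delta_l^\perp$ with $f_w=0$ after measuring $X$. So measuring $X$ shrinks $\Delta_l$, and it enlarges no $\Delta_j$. This can happen only boundedly often.

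*The pairing.* Let $a,b\ge2$ and $a+b\le k$. Suppose inductively that $\Delta_{a-1}\perp\Delta_b$ and $\Delta_a\perp\Delta_{b-1}$. Then $\langle G_a,G_b\rangle$ is well defined, and at admissible $m$ it is the $(a+b)$-fold intersection form.

After wedging both factors with $m$, this identity is quadratic in each $m_v$. At inadmissible $m$ both sides vanish, because $z\cdot z=0$. So the identity holds generically. If $a+b<k$, generic surjectivity gives $\Delta_a\perp\Delta_b$, continuing the induction.

(a) Generically, $\bar\eta=\langle G_2,G_{k-2}\rangle$. So its two-fold contractions span at most $\dim\Gamma$ dimensions. The standard monomials of $\Lambda Q^*/\operatorname{Ann}(\bar\eta)$ form a simplicial complex with at most $\dim\Gamma$ edges. It therefore has boundedly many faces of size $k-1$, and their number is the dimension of the support.

(b) The space $\Delta=\bigcup_l\Delta_l$ is isotropic. If $\Gamma\ne0$, choose $0\ne w\in\Delta^\perp$. By Lemma 2, $K+\langle w\rangle$ has level $\infty$. ∎

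*Proof of Theorem 5.* Let $\eta$ be the degree-3 form of $L$. We have $\eta^{(d+1)}\wedge m=0$ at every measurement, hence generically. Lemma 7(b) gives $K$ of level 4 and bounded deficiency $e$.

Let $C$ be an admissible outcome of $K$, with a generator matrix in systematic form. Intersections of distinct rows span a subspace of $C^\perp$ that meets $C$ trivially. This subspace has dimension at most $2e$, and it distinguishes all distinct columns of weight at least 2. So there are at most $4^e$ such columns. Since $\sum_a e_a\otimes e_a=0$, at most $4^e$ unit columns have odd multiplicity. Hence at most $s=2\cdot4^e+1$ columns have odd multiplicity.

This bound survives cuts, measurements and adjoining $\mathbf 1$. Alternating Lemmas 8(a) and 7(a), raise the level to $s+1$. A column of odd multiplicity could be isolated from the other such columns by intersecting fewer than $s$ words or their complements. So none exists, and the level is $\infty$.

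Finally, apply Lemma 8(b) until the deficiency is zero. The resulting Lagrangian is flat. ∎

## 6. Codes of large slice rank are universal

**Lemma 9.** For every $h$ there is $d$ with the following property. Any self-dual code $C$ of slice rank greater than $d$ can be joined to a network of at most $h^2$ plain nodes so as to give the 1-subdivision of the complete graph on $h$ vertices. The result therefore contains every $h$-vertex graph as a vertex-minor.

*Proof.* To *contract* two points means to join them by an edge. We first obtain many direct summands isomorphic to the extended Hamming code of length 8. That code is generated by the sums $p_i+p_j$ of four disjoint pairs, together with a word $y$ meeting each pair once.

Repeatedly contracting a pair that is not in the current code produces a pairing $\{a,a'\}$ of the points, with no nontrivial union of pairs in $C$. Fix one pair $\{0,0'\}$. After naming points suitably, $C$ is generated by $\mathbf 1$ and the rows
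$$r_a=\{0,a\}+\sum_{b\ne0,a}\nu_{ab}\{b,b'\},\qquad \nu_{ab}+\nu_{ba}=1.$$
Contracting $\{b,b'\}$ simply deletes the index $b$.

Let $\tau$ be the triple-intersection form. Choose successively $x_i,y_i,z_i$, each a sum of two rows not used in earlier steps, with $\tau(x_i,y_i,z_i)=1$. Require also that $\tau(r,r',\cdot)$ vanishes on all three whenever $r,r'$ were used earlier. This is possible because the eligible sums span a subspace of bounded codimension. For $i<j<k<l$,
$$\tau(x_i+x_j,\;y_i+y_k,\;z_i+z_l)=1,\tag{2}$$
since every other term of the expansion has a unique largest index.

Step $i$ uses at most six indices $\alpha_i,\beta_i,\dots$. By Ramsey's theorem, assume that all steps use their indices in the same pattern. Assume also that $\nu_{\alpha_i\beta_j}$ depends only on $\alpha,\beta$ and on whether $i<j$, $i=j$ or $i>j$.

Call $\alpha,\beta$ *interleaved* if the values for $i<j$ and $i>j$ differ. For distinct interleaved $\alpha,\beta$, write $\alpha\prec\beta$ if the value for $i=j$ equals that for $i<j$; exactly one direction holds. Call non-interleaved $\alpha,\beta$ *matched* if the value for $i=j$ differs from the other two.

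Name the points of the pair $\alpha_i$ as $\alpha_i^-,\alpha_i^+$, and write $[\alpha_i]$ for the whole pair. With a suitable naming, $r_{\alpha_i}+r_{\alpha_j}$ for $i<j$ consists of:

- the points $\alpha_i^+$ and $\alpha_j^-$;
- the interleaved pairs between $\alpha_i$ and $\alpha_j$, with ties ordered by $\prec$;
- the pairs $[\beta_i],[\beta_j]$ for each $\beta$ matched with $\alpha$.

Suppose nothing is matched, and both interleaving and $\prec$ are transitive. Then all these words are unions of the disjoint pairs $\{a^+,b^-\}$ with $a,b$ consecutive in an interleaving class. This contradicts (2). So one of the following cases occurs. In every block of five steps, keep only the listed indices.

1. **$\alpha,\beta$ are matched.** Keep $\alpha_1,\dots,\alpha_5,\beta_2,\beta_4$. Let the four pairs $p_i$ be $\{\alpha_i^+,\alpha_{i+1}^-\}$.
2. **$\beta$ interleaves $\alpha$ and $\gamma$, which are neither interleaved nor matched.** Keep $\alpha_1,\alpha_3,\alpha_5,\gamma_1,\gamma_3,\gamma_5,\beta_2,\beta_4$. Let the four pairs be $\{\alpha_i^+,\alpha_{i+2}^-\}$ and $\{\gamma_i^+,\gamma_{i+2}^-\}$ for $i=1,3$.
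3. **$\alpha\prec\beta\prec\gamma\prec\alpha$.** Keep $\alpha_1,\beta_2,\gamma_3,\alpha_4,\beta_4,\gamma_4,\alpha_5$.

In cases 1 and 2, contract $\{\beta_2^+,\beta_4^-\}$ and $\{\beta_2^-,\beta_4^+\}$. All sums $p_i+p_j$ are then codewords, and $r_{\beta_2}+r_{\beta_4}$ gives $y$.

In case 3, contract $\{\alpha_1^+,\beta_2^-\}$ and $\{\beta_2^+,\gamma_3^-\}$. We obtain the words
$$\gamma_3^++[\gamma_4]+\alpha_4^-,\quad \gamma_3^++[\alpha_4]+\beta_4^-,\quad \gamma_3^++[\beta_4]+\gamma_4^-,\quad \alpha_4^++[\beta_4]+\alpha_5^-,$$
which generate a Hamming code.

A subcode that is self-dual on its support is a direct summand. Keep $\binom h2$ Hamming summands and contract all other points.

To the summand for a pair $w=uv$, attach a plain node $w$ along $p_4$. Its other two half-edges become the new $p_4$. This gadget contains $\mathsf Z_w+p_i$ for every $i$, and $\mathsf X_w+y$.

Now draw $h$ disjoint, unnested chords on a circle, and regard each chord as a plain node. Insert the four pairs of gadget $uv$ into the circle: one on each side of the first end of $u$, and one on each side of the first end of $v$. Nest the insertions for different gadgets, and let the points of $y$ face the chord ends.

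The arc under $u$ gives the vector $\mathsf X_u+\sum_{w\ni u}\mathsf Z_w$. The word $y$ extends to $\mathsf X_w+\mathsf Z_u+\mathsf Z_v$, since the two intervening arcs contain an even number of pairs of each other gadget. These vectors generate the Lagrangian of the subdivided complete graph. ∎

## 7. Routing in networks

In this section networks have no root points.

A *$t$-clique* is a family of $t$ edge-disjoint connected subgraphs, each with an edge, any two of which share a node. For a cut of order less than $t$, exactly one side contains a whole member of the clique. The other side is *small*.

We always take $t$ large compared with the orders under discussion, so that the unions of small sets we form are small. We put all degree-0 nodes into every small set.

A small set is *linked* if no small superset has lower order. A network is *tidy* if its nodes are normal, and no node lies in a small set of order less than its degree. The positive-degree nodes of a tidy network form a loopless 4-edge-connected graph. The complement of a linked set is connected.

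**Lemma 10.** Let $Z$ be small of order $k$, and fix $k'$. The nodes connected to $Z$ within small supersets of order at most $k'$ all lie in one small set of bounded order. If the network is tidy, $Z$ is linked and $k'=k+6$, then for every other node $N$, the set $Z+N$ is linked and has order $k+\deg N$.

*Proof.* Let $Z'$ be the largest small superset of $Z$ of minimum order. By submodularity, adding $Z'$ to a small superset of $Z$ does not raise its order. A path leaving $Z'$ uses one of at most $k$ neighbours $N'$ of $Z'$. Every small superset of $Z'+N'$ has larger order than $Z'$. Apply induction on $k'-|\delta(Z')|$ to these sets, and take the union.

For the second statement, consider a small superset of $Z+N$ of order at most $k+6$. The component containing $N$ avoids $Z$. It contributes at least $\deg N$ to the order, and the rest contributes at least $k$. ∎

**Lemma 11.** Let $Z$ be linked in a tidy network. Let $B$ be a network of boundedly many plain nodes with root points $\delta(Z)$. Then the nodes outside $Z$ can be replaced by minors so that, after deleting closed circuits, the outside becomes $B$. A small set of order $k$ contains at most $k/4$ of the nodes that supply the nodes of $B$.

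*Proof.* By Lemma 10, add one node for each node of $B$, obtaining a linked set $Z^*$ in which the orders add. Replace each added node by a plain node, with one additional edge if its degree is 6. In the latter case do this through a fixed triangle minor.

Apply (Q5) to the line graph of the outside of $Z^*$, with terminals $\delta(Z^*)$. The clique members avoiding $Z^*$ give a clique minor. A separator of smaller size would contradict linkedness. So every pairing of $\delta(Z^*)$ is realized by edge-disjoint paths, and normal nodes can be measured to follow these paths.

Finally, if $X$ is small, submodularity gives $|\delta(X\cap Z^*)|\le|\delta(X)|$. Each added node in $X$ contributes at least 4 to the left side. ∎

Let $L_0$ be the Lagrangian of a tidy network. A functional $u\in L_0^*$ is *supported on $Z$* if it vanishes on all flows that are zero on $Z$. Let $\lambda(u)$ be the least order of a small support, or $\infty$ if there is none.

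If $Z$ is linked, every vector of the Lagrangian $L_0[Z]$ of the subnetwork $Z$ extends to a flow. So a functional $u$ supported on $Z$ is a functional on $L_0[Z]$. Its *weight* on $Z$ is the maximum, over admissible outcomes of $L_0[Z]$, of the number of pairs on which $u=1$.

**Lemma 12.** Weight does not decrease on passing to a linked superset of $Z$. Moreover, $\lambda(u)$ is bounded in terms of the weight $j$ alone.

*Proof.* For the first statement, use Menger's theorem to route $\delta(Z)$ to the larger boundary, and measure along the paths.

Call a positive-degree node of $Z$ *bad* if $u$ is nonzero on a vector of that node supported on its qubits. Suppose $j+1$ pairwise nonadjacent bad nodes form a linked set. Route all their edges to $\delta(Z)$ and measure the other nodes.

On each bad node, $u$ is a nonzero functional, and no nonempty qubit set has $\rho=0$. By Lemma 1 in degree 1, $u$ is nonzero on some admissible outcome of that node. This gives weight at least $j+1$, a contradiction. Hence, by greedy choice and Lemma 10, all bad nodes lie in a small set $Z_1$ of bounded order.

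Replace every positive-degree node of $Z$ by a plain or triangle minor, and contract the outside to a vertex $b$. The resulting graph is 4-edge-connected: moving a triangle to its majority side does not enlarge a cut, and there are no loops.

The functional $u$ becomes a signature on this graph. Decompositions into $\deg(b)/2$ closed trails through $b$ are admissible measurements. So (Q6) shows that $u$ is supported, in this minor, on a set of bounded order. The original nodes meeting that set form a small set $Z_2$ of bounded order.

On $Z$, a flow that is zero on $Z_1\cup Z_2$ differs from a lifted flow of the minor only by qubit-supported vectors at nodes that are not bad. Thus $Z_1\cup Z_2$ supports $u$. ∎

## 8. The structure around a circle graph

**Proposition 13.** For every $H$ there is $p_0$ such that the following holds for all large $r$. Let $J$ be a circle graph, vertex-minor-minimal with rank-width at least $r$. Let $G$ be an $H$-free graph having $J$ as a vertex-minor on a set $S$. Then $L(G)$ is within distance $p_0$ of a normal network in which each node contains less than half of $S$.

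*Proof.* For a graph $H'$, let $\pi(H')$ be the bound of Theorem 5 for the value $d$ given by Lemma 9 with $h=|V(H')|$. Put
$$p_1=\pi(H),\qquad p_0=p_1+\pi((p_1+1)H),\qquad p=p_0+1.$$

Induct on $|V(G)|$. If $V(G)=S$, then $G$ is a circle graph, and its chord diagram gives a network of plain nodes. Otherwise, measure a vertex outside $S$ while retaining $J$, apply induction, and restore the vertex as a degree-0 node. Then $L=L(G)$ is within distance $p$ of a suitable network $L_0$. We must improve $p$ to $p_0$.

Every order below is bounded in terms of $H$, and $r$ is chosen last.

**Step 1: a tidy network.** By (Q2), every cut of bounded order has a side with boundedly many qubits of $S$. Provisionally call that side small.

If a small set of positive-degree nodes has order at most 4 and contains a node of larger degree, merge the set and apply Lemma 3. The sum over all qubits of the degree of their node decreases. So this process ends in a tidy network.

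We claim that a large clique defines the same small sets. Measure the qubits outside $S$ as for $J$, apply Lemma 3 to each node, and suppress small sides of order at most 2. This gives a large 4-edge-connected graph of maximum degree 6, with a qubit of $S$ at each node. Every cut of bounded order has a bounded side, so the tree-width is large.

By (Q4), this graph immerses a large grid. The unions of the $i$th row and $i$th column lift to a clique in the original network. Each member meets many qubits of $S$, which proves the claim.

**Step 2: perturbations inside a linked set.** Suppose a Lagrangian $L'$ is $H'$-free, and all its vectors, as functionals on $L_0$, are supported on a linked set $Z$.

Then $L'$ contains every flow that is zero on $Z$. The outside is connected, so by (F3), $L'$ is the same network with $Z$ replaced by one node $L'[Z]$. Lemmas 9 and 11 bound the slice rank of every outcome of $L'[Z]$. By Theorem 5,
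$$L'[Z]\text{ is within distance }\pi(H')\text{ of a flat Lagrangian.}\tag{3}$$

Let $U\subseteq L_0^*$ be the space of functionals given by $L$. It has dimension at most $p$. By Lemma 12, choose $\theta$ so that $\lambda(u)>\theta$ forces weight greater than $8(p+p_1)$. Call such weights *large*.

Let $U_0$ be the span of the $u\in U$ with $\lambda(u)\le\theta$. It is supported on a linked set $Z_0$ of bounded order. Steps 3 and 4 prove
$$\dim U/U_0\le p_1.\tag{4}$$

**Step 3: localizing $U$ in a minor.** We take the same minors of $L$ and $L_0$, keeping a tidy network, a large clique, and a linked set $Z$ supporting $U_0$. We maintain two conditions:

(i) each $u\in U\setminus U_0$ supported on $Z$ has large weight;

(ii) each $u\in U$ not supported on $Z$ has $\lambda(u)>\theta$.

They hold initially with $Z=Z_0$. Each round will enlarge the subspace supported on $Z$, so there are at most $p$ rounds.

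Let $\mathcal A$ be the set of elements of $U$ not supported on $Z$ at the start of a round, and choose $u\in\mathcal A$.

*The target.* Form a plain network $B$ from two closed trails $P_0,P_1$ and further trails $P_j$ pairing up $\delta(Z)$. Divide each trail into many consecutive segments. For every $j\geq1$, let each segment of $P_0$ meet each segment of $P_j$ in one node. There are no other nodes. Pairing segments of $P_0$ with segments of $P_1$ gives a clique for which $Z$ and all nodes of $B$ are linked.

By Lemma 11, we can reach $Z\cup B$ by replacing one node at a time. There $u$ is a signature outside $Z$. Cut $P_0$ and $P_1$ at one edge each, and take partial sums of the signature along each trail. Colour each node by the sum of its two partial sums.

By repeated bipartite Ramsey, keep many segments of every trail so that the kept nodes on each $P_j$, $j\ge1$, have one colour. Remove the other nodes by measuring along the trails. After adding a constant to the partial sums on each $P_j$, the two sums agree at every node. So $u$ is now supported on $Z$ and the ends of two edges. Thus $\lambda(u)$ is bounded in terms of $|\delta(Z)|$.

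The cliques before and after this thinning define the same small sets of bounded order. They lift to all earlier networks in the sequence, and $Z$ is linked throughout. By the last assertion of Lemma 11, they agree with the old clique in the starting network.

*Keeping the sequence tidy.* After each replacement, replace every degree-6 node violating tidiness by its triangle minor. Then replace each maximal small set of positive-degree nodes of order at most 2 by an edge or by nothing. This restores tidiness.

It does not obstruct the remaining replacements, since triangles realize every pairing and the nodes of $B$ are linked. It does not touch $Z$, since $|\delta(X\cap Z)|\le|\delta(X)|$ for small $X$.

Every new connected small set violating tidiness meets the replaced node, if we subdivide its replacement edges by dummy nodes. By Lemma 10, one replacement together with its tidying changes only a small set of order at most an absolute constant $c$. Hence each $\lambda$ drops by at most $c$ per step.

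*Stopping.* Choose $\Theta\ge\theta+c$ at least as large as the final bound on $\lambda(u)$. Stop at the first network in which some $u'\in\mathcal A$ has $\lambda(u')\le\Theta$.

All members of $\mathcal A$ still have $\lambda>\theta$, and the functionals supported on $Z$ are unchanged. In particular $U$ maps injectively. So the measurements are admissible for $L\cap L_0$, and $U$ is still the space of functionals given by the minor of $L$.

Enlarge $Z$ to a linked set of bounded order that also supports $u'$. Lemma 12 gives (i), and (ii) holds as well. This completes the round.

**Step 4: proof of (4).** In the final minor, all of $U$ is supported on $Z$. By (3), $L[Z]$ is within distance $p_1$ of a flat Lagrangian $L_1$. The distance $D$ from $L_0[Z]$ to $L_1$ is at most $p+p_1$. We show that every $y\in L_1$, as a functional on $L_0[Z]$, has weight at most $8D$.

For a flat Lagrangian and an admissible $m$, each pair of the outcome has a unique lift with qubit part in $\langle m\rangle$. At most two of these lifts involve any given qubit. This is because changing the measurement there gives another matching at distance at most 1.

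Take $m$ attaining the weight of $y$. We have $\dim(L_1\cap\langle m\rangle)\le D$. Changing $m$ at a qubit used by this intersection lowers its dimension, and one of the two changes stays admissible for $L_0[Z]$. After at most $D$ changes, $m$ is admissible for both Lagrangians. The number of pairs on which $y=1$ has dropped by at most $2D$.

The two outcomes are matchings at distance at most $D$, so they share all but at most $2D$ pairs. For a shared pair, the difference of its two lifts lies in $\langle m\rangle\cap(L_0[Z]+L_1)$. This space has dimension at most $D$, and each qubit occurs in at most four of the differences. So at most $4D$ differences are nonzero. When the difference is zero, the lift lies in $L_1$ and $y$ vanishes on it. This proves the bound $8D$.

The vectors of $L[Z]\cap L_1$ give a subspace of $U$ of codimension at most $p_1$. None of its elements has large weight, so by (i) it lies in $U_0$. This proves (4).

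**Step 5: conclusion.** Return to the network of Step 1, and put
$$L'=\{x\in L_0:U_0(x)=0\}+\{y\in L: y\text{ acts on }L_0\text{ as an element of }U_0\}.$$
This is a Lagrangian within distance $p_1$ of $L$, and its functionals on $L_0$ form $U_0$. By (Q7) it is $(p_1+1)H$-free.

By (3) and Theorem 4, we can replace $L'[Z_0]$ by a normal network at cost $\pi((p_1+1)H)$. The total distance from $L$ is at most $p_0$. Since $Z_0$ is small, every new node contains less than half of $S$. ∎

## 9. Proofs of the main theorems

### Theorem A: existence

Put $\ell=p_0+2$, and take $r$ large and $k$ larger. Let $G'$ be a minimal vertex-minor of $G$ in which $I$ is present and well-linked. By (Q1) and (Q2), $G'$ has a vertex-minor $J$ on a set $S$ as in Proposition 13.

**Claim.** If $\rho_{G'}(Y)\le\ell$ and $Y$ contains more than half of $S$, then $|Y\cap I|>\ell$.

Suppose not, and put $X=Y\setminus I$, so that $\rho(X)\le2\ell$. For $A\subseteq V(G')\setminus X$ and $D\subseteq X$, define $f_A(D)=\rho(A\cup D)$. With $L=L(G')$, let $P_A$ be the projection of $L_{A\cup X}$ to $X$. Then
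$$f_A(D)=\rho(A)+|D|-\dim\{y\in P_A:\operatorname{supp}y\subseteq D\}.$$
Since $L_X\subseteq P_A\subseteq L_X^\perp$, there are boundedly many functions $f_A$ up to additive constants. Also $f_A(D)\ge f_A(\emptyset)+\rho(D)-4\ell$, so every minimizer has $\rho(D)\le4\ell$.

By (Q2), a minimizer contains either boundedly many vertices of $S$ (call it *light*) or all but boundedly many (call it *heavy*). The minimizers of $f_A$ form a lattice. So the union of the light ones is light, and the intersection of the heavy ones is heavy.

Hence some $v\in S\cap X$ lies in every heavy minimizer and no light one, for all $A$. Then $D$ and $D+v$ are never both minimizers for $D\subseteq X-v$, and
$$\rho_{G'-v}(A\cup D)\ge\max(f_A(D),f_A(D+v))-1\ge\min f_A.$$
So $I$ is well-linked in $G'-v$, a contradiction. This proves the claim.

Apply Proposition 13 to $G$, obtaining $L_0$. The qubit set $N$ of any node has $\rho_G(N)\le\ell$. The claim gives $|I\setminus N|>\ell$, so $|I\cap N|\le\ell$ by well-linkedness.

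It remains to convert $L_0$ into a diagram. We have $\dim(L_0\cap\langle\mathsf Z_v:v\in V\rangle)\le p_0$. Swapping $\mathsf X_v$ and $\mathsf Z_v$ at a qubit used by this intersection lowers its dimension, and moves $L_0$ by at most 1. So, at total distance $p:=2p_0$, we may assume that the all-$\mathsf Z$ measurement is admissible. Then $L_0=\{(x,A'x)\}$ for a symmetric matrix $A'$, which differs from the adjacency matrix of $G$ by rank at most $p$.

The all-$\mathsf Z$ measurement pairs the half-edges of each node into at most three strands. By admissibility and normality, the strands of each component form one closed tour. Place the strands as points on a circle in tour order, using disjoint arcs for different components. Add unused points as needed.

For a qubit $v$, choose a vector $y_v$ of its node whose $\mathsf X$-part is exactly $v$. It is odd on zero or two strands, and this defines the chord of $v$. By orthogonality, the lift of a strand contains $\mathsf Z_w$ exactly when that strand is an end of the chord of $w$. Extend $y_v$ to a flow along the arc under its chord. For $w$ in another node, this flow contains $\mathsf Z_w$ exactly when the two chords cross. So we have a three-point diagram for $A'$.

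### Theorem A: the algorithm

Closed sets, minimizers of $\rho$, and well-linkedness can be computed by submodular minimization. We find $G'$ by removing one vertex at a time, and then find $J$ in the same way using (Q1).

In Proposition 13, the cliques and Steps 3 and 4 are used only in the analysis. For each added vertex, the algorithm:

1. tidies the network;
2. finds $U_0$ and $Z_0$ by listing all edge cuts of bounded order;
3. forms $L'$, and applies Theorems 5 and 4 to $L'[Z_0]$.

The proofs of Lemma 3 and Theorem 4 are polynomial-time procedures. The final case of Theorem 4 only requires solving the linear system (1) and pairing equal points.

For Theorem 5, try all bounded sequences of moves, and keep a result that is flat and close enough. There are polynomially many closed sets of bounded rank, any admissible measurement of them will do, and there are boundedly many enlargements. It remains to compute the vectors $u$ of Lemma 7. Any $u\in W$ with $0\ne\bar u\in\Sigma$ will do.

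The form $\eta$ is found by linear algebra in $\mathbb F_2[W]/\mathfrak a^{k+1}$, which has polynomial dimension. Here $|R|=|\delta(Z_0)|$ is bounded, and hence so is $\dim Q$. So the construction of $\Sigma$ from $\bar\eta$ uses boundedly many field operations and zero tests.

The field elements involved are rational functions of polynomial degree that can be evaluated in polynomial time. The zero tests, including the test for flatness, can therefore be done by random evaluation in a large field of characteristic 2. Finally, the condition $\bar u\in\Sigma$ is $\mathbb F_2$-linear in $u$. Polynomially many random evaluations give its equations with exponentially small error probability. ∎

### Theorem B

Take $k$ large, and in particular larger than $(p+2)^2$. In a $k$-rank-connected graph every $k$-set is well-linked. Let $G_0$ be the perturbation given by Theorem A.

Each part $N$ has $\rho_G(N)\le p+2$ and a large complement, so $|N|\le p+2$. Call $N$ *good* if it has at most two vertices, each with a chord, and these chords are distinct. Any other part has $\rho_{G_0}(N)<|N|$.

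At most $p$ parts are not good. Otherwise a union $X$ of $p+1$ of them would satisfy $\rho_G(X)<|X|\le k$. Isolate the vertices of these parts, by a further perturbation of rank at most $2p(p+2)$.

In a good part, two chords with a common end can be moved slightly so that they cross or not, as required. The result is a circle graph. ∎

### Theorem C

Up to normalization, the amplitude of the graph state against a product state is
$$Z_G(\alpha,\beta)=\sum_{S\subseteq V}(-1)^{|E(G[S])|}\prod_{v\in S}\beta_v\prod_{v\notin S}\alpha_v .$$
We compute it exactly for weights in $\mathbb Q(i)$. Let $n=|V|$, and take $k>2(p+2)$ as in Theorem A.

*A balanced decomposition.* We adapt the procedure of [16]. Start with $X=V$, and repeat the following while $|X|>2n/3$.

If $\rho(X)<k$, remove a vertex from $X$. If $\rho(X)=k$, let $I\subseteq V\setminus X$ index a column basis of the cut matrix. Submodularity gives $\rho(X\cap Y)\le\rho(Y)+|Y\cap I|$ for all $Y$. There are two cases.

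- If some $Y$ witnesses that $I$ is not well-linked, replace $X$ by the larger of $X\cap Y$ and $X\setminus Y$.
- Otherwise apply Theorem A. Stop if all parts have size at most $2n/3$. If a part $N$ is larger, replace $X$ by $X\cap N$.

Both replacements give $\rho(X)<k$ and $|X|>n/3$. So we end either with a suitable diagram or with a balanced cut of rank at most $k$. Deleting the edges of such a cut is a rank-$2k$ perturbation. In either case, a bounded-rank perturbation $G_0$ of $G$ has a three-point diagram with parts of size at most $2n/3$.

*Perturbations.* A rank-$q$ perturbation is a composition of at most $q+1$ complementations of vertex sets. Also
$$(-1)^{\binom j2}=\tfrac{1-i}2\,i^j+\tfrac{1+i}2\,(-i)^j .$$
So $Z_G$ is a combination of boundedly many values of $Z_{G_0}$, with weights multiplied by powers of $i$. In the same way, $Z_{G_0[N]}$ reduces to $Z_{G[N]}$.

*The diagram.* For a part $N$ and an even subset $s$ of its three points, let $Z_N(s)$ be the sum of the terms of $Z_{G_0[N]}$ whose chords add up to $s$ modulo 2. Four sign-twisted evaluations of $Z_{G_0[N]}$ determine these four numbers.

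Crossing parity is bilinear. Hence $Z_{G_0}$ is the sum, over choices of at most one chord $s_N$ per part, of $(-1)^{\text{crossings}}\prod_NZ_N(s_N)$.

Number the points around the circle, adding a dummy point if their number is odd. Let $E$ be the skew matrix with all entries 1 above the diagonal. Let $M$ be the skew matrix with
$$M_{ab}=(-1)^{a+b-1}Z_N(\{a,b\})/Z_N(\emptyset)$$
for $a<b$ in the same part $N$, and zero between parts. The Pfaffian sum formula gives
$$Z_{G_0}=\operatorname{Pf}(E+M)\prod_NZ_N(\emptyset).$$
Zero denominators are handled by adding a common variable to all $Z_N(\emptyset)$ and interpolating.

Each $G[N]$ is $H$-free. The running time therefore satisfies
$$T(n)\le C\sum_jT(n_j)+n^{O(1)},\qquad n_j\le 2n/3,\quad \sum_j n_j\le n,$$
with $C$ depending only on $H$. This is polynomial, and all numbers involved have polynomial bit length.

*Sampling.* We use the method of Bravyi, Gosset and Liu [3]. Start with a uniformly random string, which is the distribution of a graph state in the standard basis. When the computation chooses its next qubit and basis, rotate that qubit and resample its bit conditionally on all the other bits. This needs two product-state amplitudes, and it preserves the correct distribution even when the choices are adaptive.

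Approximating the bases to polynomially many bits gives exponentially small total variation error. ∎
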